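\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem{conj}[thm]{Conjecture}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\tame}{\mathrm{tame}}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title{Misiurewicz polynomials and Hilbert irreducibility}
\author{Claude}
\date{Autonomous unpublished manuscript}

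\begin{abstract}
Let $d$ be a prime power. The Misiurewicz parameters of the family $z^d+c$
are algebraic integers, often compared with roots of unity and singular moduli.
We prove a Hilbert irreducibility theorem for them. If $P(c,y)$ is any
irreducible polynomial over a number field $K$ containing the $d$-th roots of
unity, then $P(c_0,y)$ is irreducible over $K(c_0)$ for \emph{every}
Misiurewicz parameter $c_0$ whose tail length $m$ is sufficiently large and
whose period $n$ is sufficiently divisible, provided that $n\nmid m-1$.
We also obtain results on periodic points and dynamical units that require
$n$ only to be large. The proof combines the arithmetic Hodge index theorem
with a $p$-adic splitting of the dynatomic curves.
\end{abstract}

\maketitle

\section{Introduction}
Let $d\geq 2$ be an integer, and write $f_c(z):=z^d+c$. The orbit of the critical
point $0$ is given by the polynomials $a_i:=f_c^i(0)\in\ZZ[c]$.
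A parameter $c_0$ is \emph{postcritically finite} (or \emph{PCF}) if this orbit is
finite. It is a \emph{Misiurewicz parameter of type $(m,n)$} if the orbit enters a cycle
of exact period $n$ after exactly $m\geq 1$ steps. In that case $m\geq 2$, and
$a_{m+n-1}(c_0)=\zeta a_{m-1}(c_0)$ for a $d$-th root of unity $\zeta\neq 1$
lying in $\QQ(c_0)$. The parameters with given $m$, $n$, and $\zeta$ are the roots of
the monic \emph{Misiurewicz polynomial} $G_{d,m,n}^{\zeta}\in\ZZ[\zeta][c]$
of \cite{BG1}. When $n\nmid m-1$, it is
\begin{equation}
\label{eq:Gdef}
G_{d,m,n}^{\zeta}=\prod_{\ell|n}\big(a_{m+\ell-1}-\zeta a_{m-1}\big)^{\mu(n/\ell)}.
\end{equation}
We will also need the \emph{dynatomic polynomials}
\[\Phi_n(c,z):=\prod_{\ell|n}\big(f_c^{\ell}(z)-z\big)^{\mu(n/\ell)}\in\ZZ[c,z],
\qquad \nu_n:=\deg_z\Phi_n.\]

Misiurewicz parameters share many features with roots of unity and with CM points on
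modular curves. For instance, they are equidistributed with respect to the
bifurcation measure \cite{FG15}, and they are among the special points in the
dynamical Andr\'e--Oort conjecture of Baker and DeMarco \cite{BD13}.
Their Galois theory is much less developed. The first problem is the following
form, due to Benedetto and Goksel \cite{BG1,BG2}, of a conjecture of Milnor \cite{Milnor12}.

\begin{conj}
\label{conj:irr}
The polynomial $G_{d,m,n}^{\zeta}$ is irreducible over $\QQ(\zeta)$.
\end{conj}

Eisenstein-type arguments prove this for various prime powers $d$ when
$n\leq 3$; see \cite{BG1,BEK,Gok19,Gok20}. For prime $d$ and any $n$,
Goksel \cite{Gok20} bounded the number of irreducible factors independently of $m$.
Benedetto and Goksel \cite{BG2} present Conjecture~\ref{conj:irr} as one part of the
larger problem of understanding the fields $\QQ(c_0)$.
Many aspects of that problem, such as finding the periodic points of $f_{c_0}$ that lie in
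$\QQ(c_0)$, or the relations among the units $a_i(c_0)$, are
instances of a single question.

\begin{question}
\label{ques:hilbert}
Let $P(c,y)$ be an irreducible polynomial over a number field $K\supseteq\QQ(\zeta)$.
For which Misiurewicz parameters $c_0$ is $P(c_0,y)$ irreducible over $K(c_0)$?
\end{question}

Hilbert's theorem gives no information here, because the field $K(c_0)$ changes with $c_0$.
For roots of unity, the corresponding problem was solved by Dvornicich and Zannier \cite{DZ07};
see also \cite{Zan10}. In that setting there are genuine exceptions, which come from the
covers $x\mapsto x^j$. Our main result shows that for Misiurewicz parameters of
suitable types, there are no exceptional polynomials at all.

\begin{thm}
\label{thm:main}
Let $d$ be a prime power, let $\zeta\neq 1$ be a $d$-th root of unity, and let
$K\supseteq\QQ(\zeta)$ be a number field. Let $P\in K[c,y]$ be irreducible, with $\deg_y P\geq 1$.
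There is an integer $T\geq 2$ with the following property. If
\[m\geq T,\qquad T\,|\,n,\qquad\text{and}\qquad n\nmid m-1,\]
then $G_{d,m,n}^{\zeta}$ is irreducible over $K$, and for each of its roots $c_0$,
the polynomial $P(c_0,y)$ is irreducible over $K(c_0)$.
\end{thm}

Applied to a primitive element of a splitting field, the theorem says that specializing at
$c_0$ preserves Galois groups. It also yields explicit sequences that work for all $P$ at once.

\begin{cor}
For each $j\geq 2$, let $c_j$ be any Misiurewicz parameter of type $(j,j!)$ for $z^2+c$.
For every number field $K$ and every irreducible $P\in K[c,y]$ with $\deg_yP\geq 1$,
the polynomial $P(c_j,y)$ is irreducible over $K(c_j)$ for all but finitely many $j$.
\end{cor}

In several cases of dynamical interest, we can drop the hypothesis $T|n$.

\begin{thm}
\label{thm:nodiv}
Let $d$ be a power of a prime $p$, let $\zeta$ and $K$ be as in Theorem~\ref{thm:main},
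and let $\ell\geq 1$. Let $g_1,\dots,g_r\in\QQ(\zeta)[c]$ be nonconstant, squarefree, and
pairwise coprime. If $m$ and $n$ are both sufficiently large and $n\nmid m-1$, then
$G_{d,m,n}^{\zeta}$ is irreducible over $K$, and each of its roots $c_0$ has the following properties.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item The Galois group of $\Phi_\ell(c_0,z)$ over $K(c_0)$ is the full wreath product
$(\ZZ/\ell\ZZ)\wr S_{\nu_\ell/\ell}$.
\item The elements $\zeta,g_1(c_0),\dots,g_r(c_0)$ of $\QQ(c_0)^{\times}$ are independent
modulo $p$-th powers.
\end{enumerate}
\end{thm}

In part~(2) one may take the $g_i$ to be distinct Gleason polynomials, or distinct Misiurewicz
polynomials attached to $\zeta$. Their values at $c_0$ are then algebraic units
\cite[Theorems~1.4 and~1.8]{BG1}. Thus any fixed list of the dynamical units of
\cite{BG1,BG2} is multiplicatively independent at all these parameters.

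It is necessary that both $m$ and $n$ be large. The polynomial $\Phi_n(c,y)$ depends only on $n$,
and $y^d+c-\zeta a_{m-1}(c)$ depends only on $m$. Both are irreducible (the second is Eisenstein at $c$),
and at any root $c_0$ of $G_{d,m,n}^{\zeta}$ they acquire the roots
$a_m(c_0)$ and $a_{m+n-2}(c_0)$, respectively.
We have not been able to remove the hypotheses $n\nmid m-1$ and $T|n$.
The second reflects a limit of our method, which finds its obstructions above $p$: for $d=2$
and odd $n\geq 3$, the unit $c_0$ is a cube at every place of $\QQ(c_0)$ above $2$.
We prove nothing when $d$ is not a prime power, or when the critical point is periodic.

The proof rests on the following observation. After a fixed point of $f_c$ is marked, the
dynatomic curve $\Phi_n=0$ splits into $\nu_n$ disjoint sheets over a $p$-adic disk whose
radius is \emph{greater than $1$} and independent of $n$. Each Misiurewicz parameter of period $n$
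determines $n$ points of this curve. Its local conjugates place about $nd^m$ points on every
sheet that they meet, because inertia is large and Frobenius acts through the dynamics.
The Hodge index theorem then forces each Galois orbit to meet almost every sheet.
The same holds after pulling back to any cover of the parameter line.

The principle that the factors of a fiber must be evenly shared among the branches of a curve
goes back to Sprind\v{z}uk \cite{Spr83} and Bombieri \cite{Bom83}. Our inequality is a
version on varying curves of the quantitative equidistribution theorem of
Favre and Rivera-Letelier \cite{FRL06}, and it uses the potential theory of \cite{Thu05}.
Our treatment of wild covers borrows the normal forms for Kummer extensions found in
\cite{Epp73,Kato89}. The use of Chebotarev's theorem over finite fields to prove
Hilbert irreducibility is classical; see \cite{Fried74,Zan10}.

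The paper is organized in five further sections.
Section~\ref{sec:local} describes Misiurewicz parameters and dynatomic curves $p$-adically,
and Section~\ref{sec:hodge} proves the equidistribution inequality.
We then show that Misiurewicz parameters do not lift to a given cover of the line, treating
covers that split at $p$ in Section~\ref{sec:split} and wildly ramified covers in
Section~\ref{sec:wild}. In Section~\ref{sec:finish}, we treat the remaining covers and deduce
Theorems~\ref{thm:main} and~\ref{thm:nodiv}.

\section{Local results}
\label{sec:local}
From now on, $d$ is a power of the prime $p$, and $\zeta\neq 1$ is a fixed $d$-th root of unity.
Fix an embedding $\Qbar\subseteq\CC_p$, and set
\[K_0:=\QQ(\zeta),\qquad k_0:=\QQ_p(\zeta),\qquad \pi:=\zeta-1.\]
Then $k_0$ has uniformizer $\pi$ and residue field $\FF_p$. We normalize the valuation by $v(\pi)=1$,
so that $v(p)\geq 1$. We write $[\alpha]$ for the Teichm\"uller lift of $\alpha\in\overline{\FF}_p$.

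Call a type $(m,n)$ \emph{admissible} if $m\geq 3$ and $n\nmid m-1$, and put $N:=d^{m-1}$.
A statement holds for \emph{large} types if it holds whenever both $m$ and $n$ exceed some constant.
Such constants, and those implied by $O(\cdot)$, may depend on $d$ and on the fields, covers,
and polynomials fixed in advance, but not on $m$ or $n$.

It is convenient to mark a fixed point $t$ of $f_c$, that is, to substitute
\[c=t-t^d.\]
Viewing each $a_i$ as a polynomial in $t$, we find by induction that
\begin{equation}
\label{eq:aimodp}
a_i\equiv t-t^{d^i}\pmod p.
\end{equation}
Let $Z_{m,n}$ be the set of roots of $G_{d,m,n}^{\zeta}(t-t^d)$. Let $\Xi_n$ be the set of
elements of $\overline{\FF}_p$ of degree $n$ over $\FF_d$, so that $\#\Xi_n=\nu_n$.

The valuations in the next lemma are essentially those of \cite[Theorem~1.4]{BG1}, and the
derivative is computed as in the appendix to \cite{Eps12}.

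\begin{lemma}
\label{lem:cluster}
Let $(m,n)$ be admissible.
\begin{enumerate}[label=\textup{(\alph*)}]
\item Reduction maps $Z_{m,n}$ onto $\Xi_n$. Each fiber, which we call a \emph{cluster}, consists of $N$ simple roots.
If $t_0\in Z_{m,n}$ reduces to $\alpha$, then $v(t_0-[\alpha])=1/N$.
\item For $t_0\in Z_{m,n}$, the element $a_{m-1}(t_0)$ is a $v$-adic unit, and
$\pi a_{m-1}(t_0)=u^d(1+\epsilon)$ for some $u,\epsilon\in k_0(t_0)$ with $v(\epsilon)\geq 1/d$.
\item If $k/k_0$ is Galois of degree less than $N$, then the inertia group of $k$ acts
transitively on each cluster.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $A_\ell:=a_{m+\ell-1}-\zeta a_{m-1}$. By~\eqref{eq:aimodp}, we have
$A_\ell\equiv(t-t^{d^\ell})^N\pmod\pi$. Hence~\eqref{eq:Gdef} gives
\[G_{d,m,n}^{\zeta}(t-t^d)\equiv\pm\prod_{\alpha\in\Xi_n}(t-\alpha)^N\pmod\pi.\]
Each $\alpha\in\Xi_n$ therefore carries $N$ roots, counted with multiplicity, and these are the roots of $A_n$
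that reduce to $\alpha$. Let $t_0$ be one of them.

Set $u_j:=a_{n+j}(t_0)-a_j(t_0)$. Then $v(u_j)>0$, and the binomial theorem gives
\begin{equation}
\label{eq:urec}
v(u_{j+1}-u_j^d)\geq v(p)+v(u_j)>1.
\end{equation}
We have $u_{m-1}=\pi a_{m-1}(t_0)$. The reduction $\alpha-\alpha^N$ of $a_{m-1}(t_0)$ is nonzero
because $n\nmid m-1$, so $v(u_{m-1})=1$. Descending induction using~\eqref{eq:urec} shows that
$v(u_j)=d^j/N$ for $0\leq j\leq m-1$. Part~(b) follows with $u=u_{m-2}$.
Writing $\delta:=t_0-[\alpha]$, we have $u_0\equiv\delta-\delta^{d^n}\pmod p$, and hence $v(\delta)=1/N$.

With primes denoting derivatives in $c$, we have $a_i'\equiv 1\pmod p$ for $i\geq 1$, and
\[A_n'=1-\zeta+d\big(a_{m+n-2}^{d-1}a_{m+n-2}'-\zeta a_{m-2}^{d-1}a_{m-2}'\big).\]
The expression in parentheses has positive valuation at $t_0$, and $dc/dt$ is a unit there. Thus the
coefficient of $X$ in $A_n(t_0+X)$ has valuation $1$. In particular $t_0$ is a simple root,
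which finishes part~(a).

Modulo $\pi$, the polynomial $A_n$ is a polynomial in $t^N$. So the coefficients of $X^2,\dots,X^{N-1}$
in $A_n(t_0+X)$ are divisible by $\pi$, while that of $X^N$ is a unit. By the Newton polygon, every other point
$t_1$ of the cluster satisfies $v(t_1-t_0)=1/(N-1)$.

The inertia group of $k_0$ is transitive on the cluster because $v(\delta)=1/N$, and
$k_0^{\ur}(t_0)$ has value group $\frac1N\ZZ$. Since $N$ and $N-1$ are coprime, the stabilizer of $t_0$ is
transitive on the other $N-1$ points. The action is therefore doubly transitive.
A normal subgroup of index less than $N$ cannot act trivially, so it acts transitively. This proves part~(c).
\end{proof}

Let $\DD$ be the open Berkovich disk $|t|^d<|p|^{-1}$ over $\CC_p$.

\begin{lemma}
\label{lem:sheets}
Let $n\geq 1$. The part of the curve $\Phi_n(t-t^d,z)=0$ lying over $\DD$ is the disjoint union of the open sets
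\[U_\alpha:=\big\{|t-z-[\alpha]|<1\big\},\qquad\alpha\in\Xi_n,\]
and each $U_\alpha$ maps isomorphically onto $\DD$.
\end{lemma}

\begin{proof}
Take a point of the curve over $\DD$, with coordinates in some valued extension of $\CC_p$.
The sequence $\xi_i:=t-f_c^i(z)$ has period dividing $n$, and
\[\xi_{i+1}=t^d-(t-\xi_i)^d=\xi_i^d+pH(t,\xi_i)\]
for a form $H$ of degree $d$ with integer coefficients. Let $\rho:=\max\{1,|t|\}$.
If some $|\xi_i|$ exceeded $\rho$, the sequence would tend to infinity. Hence
$|\xi_{i+1}-\xi_i^d|\leq|p|\rho^d<1$ for all $i$. Periodicity now forces $|\xi_i|\leq 1$, and
the reduction of $\xi_0$ lies in $\FF_{d^n}$.

The disjoint open sets $U_\alpha$, for $\alpha\in\FF_{d^n}$, therefore cover the curve over $\DD$.
Each is finite and flat over $\DD$, and we may compute its degree at $t=0$.
Since $\Phi_n(0,z)$ reduces to $\prod_{\alpha\in\Xi_n}(z+\alpha)$, the degree is $1$
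for $\alpha\in\Xi_n$ and $0$ otherwise.
\end{proof}

Suppose $(m,n)$ is admissible and $t_0\in Z_{m,n}$ reduces to $\alpha$. For $j\geq m$, the point $a_j(t_0)$ has exact period $n$,
and~\eqref{eq:aimodp} shows that
\begin{equation}
\label{eq:whichsheet}
\big(t_0,a_j(t_0)\big)\in U_{\alpha^{d^j}}.
\end{equation}

Although they split $p$-adically, the dynatomic curves are connected in a strong sense.
By Bousch \cite{Bou92} for $d=2$, and by Lau and Schleicher \cite{LS94} in general (see also \cite{Mor98}),
\begin{equation}
\label{eq:wreath}
\Gal\big(\Phi_n/\Qbar(c)\big)=(\ZZ/n\ZZ)\wr S_{\nu_n/n}.
\end{equation}

\begin{lemma}
\label{lem:connected}
Let $E$ be a finite extension of $\Qbar(c)$. Then $\Phi_n(c,z)$ is irreducible over $E$ for all large $n$.
\end{lemma}

\begin{proof}
The Galois group over $E$ contains a normal subgroup of~\eqref{eq:wreath} of index at most $[E:\Qbar(c)]!$.
For large $n$, this subgroup contains the alternating group on $\nu_n/n$ letters, which is simple,
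and hence also its conjugates by $(\ZZ/n\ZZ)^{\nu_n/n}$.
These conjugates carry any root to any root in a different cycle, so the group is transitive.
\end{proof}

\section{An equidistribution inequality}
\label{sec:hodge}
Let $Y$ be a smooth, projective, geometrically irreducible curve over a number field $K$,
and let $c:Y\to\PP^1$ be a nonconstant map. Write $Y^{\an}$ for the Berkovich curve over $\CC_p$, and let
$\mu_Y$ be the pullback under $c$ of the unit mass at the Gauss point.
A \emph{test function} on $Y^{\an}$ is a function $\varphi$ that factors through the retraction onto a finite graph
with type~II vertices, and that is continuous and affine on each edge. Equivalently, it is a real linear combination of model functions.
It is defined over a finite extension of $\QQ_p$. Its \emph{energy} $\calE(\varphi)$ is the integral of $(\varphi')^2$ over the graph.

Let $W\subseteq Y(\Qbar)$ be a finite nonempty set, stable under $\Gal(\Qbar/K)$, such that $c(x)$ is a PCF
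parameter for each $x\in W$. Choose a finite Galois extension $L/K$ with $W\subseteq Y(L)$.
For each place $w$ of $L$, let $|\cdot|_w$ extend the usual absolute value on $\QQ$,
and let $\epsilon_w:=[L_w:\QQ_w]/[L:\QQ]$.

Suppose we are given radii $r_w(x)\in(0,1]$, almost all equal to $1$, such that $c$ has a $w$-adic analytic inverse on the open disk
of radius $r_w(x)$ about $c(x)$, sending $c(x)$ to $x$. Set
\[\Lambda:=\max_{x\in W}\sum_w\epsilon_w\log\frac{1}{r_w(x)}
\qquad\text{and}\qquad\tau:=\frac{\#W}{\deg c}.\]
Finally, let $\Theta$ be an upper bound, on all of the archimedean disks, for the Green function
$g_\infty:=\lim_j d^{1-j}\log^+|a_j|$ of the Multibrot set.

\begin{prop}
\label{prop:hodge}
Let $\varphi$ be a test function that is locally constant on the set $\{|c-c(x)|<1\}\subseteq Y^{\an}$ for each $x\in W$. Then
\[\bigg(\sum_{x\in W}\varphi(x)-\tau\int\varphi\,d\mu_Y\bigg)^2
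\leq[K:\QQ]\cdot\calE(\varphi)\cdot\#W\cdot(\Lambda+2\tau\Theta).\]
\end{prop}

No constant depending on $Y$ appears here. This will be essential, as our curves vary with $n$.

\begin{proof}
We use the intersection pairing on integrable adelic divisors \cite{Zha95} on $Y_L$, divided by $[L:\QQ]$ and extended
$\mathbb{R}$-linearly. We need two facts about it. First, if $\widehat B$ is the divisor $B$ with Green functions $g_w$, then
by \cite[Th\'eor\`eme~1.4]{CLT09},
\begin{equation}
\label{eq:CLT}
\widehat A\cdot\widehat B=h_{\widehat A}(B)+\sum_w\epsilon_w\int g_w\,c_1(\widehat A)_w.
\end{equation}
Second, the pairing is negative semidefinite on adelic divisors of degree zero.
This is the Hodge index theorem of Faltings and Hriljac, in the form \cite[Theorem~1.3]{YZ17}.

\smallskip
\textbf{Step 1}. For $x\in W$, define $g_{x,w}:=\log(r_w(x)/|c-c(x)|_w)$ on the image of the local inverse,
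and $g_{x,w}:=0$ elsewhere. For almost all $w$, this is the Green function of $x$ given by a smooth model of $Y$.
At the other places, we shrink the radii by an arbitrarily small amount, so that the local inverses extend past the closed disks
and the nonarchimedean radii are absolute values of algebraic numbers. We let this amount tend to zero at the end.
We obtain a semipositive adelic divisor $\widehat x$. Its curvature at $w$ is a probability measure
on the boundary of the disk about $x$, where $g_{x,w}$ vanishes.

All the $g_{x,w}$ are nonnegative, so~\eqref{eq:CLT} gives $\widehat x\cdot\widehat{x'}\geq 0$ for $x\neq x'$.
The section $1/(c-c(x))$ of $\calO(x)$ has norm $1/r_w(x)$ at $x$, and hence
\[\widehat x^{\,2}=h_{\widehat x}(x)=\sum_w\epsilon_w\log r_w(x)\geq-\Lambda.\]

\textbf{Step 2}. Let $\widehat H$ be the pullback under $c$ of the divisor $\infty$, with Green functions
$g_\infty$ at the archimedean places and $\log^+|\cdot|_w$ at the others. It is the uniform limit of $d^{1-j}$ times the
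pullback under $a_j$ of the standard adelic divisor on $\PP^1$. Thus $\widehat H$ is semipositive, $\widehat H^2=0$, and
$h_{\widehat H}$ vanishes on $W$.

At a finite place, $g_{x,w}$ vanishes above the Gauss point, so its integral against $c_1(\widehat H)_w$ is zero.
At an archimedean place, Jensen's formula shows that this integral is the mean of $g_\infty$ on the boundary circle,
because $g_\infty(c(x))=0$. Therefore $\widehat H\cdot\widehat x\leq\Theta$. It follows that the degree zero divisor
$\widehat D:=\sum_{x\in W}\widehat x-\tau\widehat H$ satisfies
\[-\widehat D^2\leq\#W\cdot(\Lambda+2\tau\Theta).\]

\textbf{Step 3}. Enlarging $L$, assume $\varphi$ is defined over the closure of $L$ in $\CC_p$.
Consider the places $w$ of $L$ that are induced by $K$-embeddings $L\to\CC_p$, and choose one embedding for each.
Their total weight is $s\geq 1/[K:\QQ]$. Let $\widehat V$ be the zero divisor, with Green function $\varphi$ at
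each such place (via the chosen embedding) and $0$ at all others.
Each embedding permutes $W$, and $\varphi$ is constant on the disk about each point of $W$. Hence
\[\widehat V^2=-s\,\calE(\varphi)\qquad\text{and}\qquad
\widehat D\cdot\widehat V=s\bigg(\sum_{x\in W}\varphi(x)-\tau\int\varphi\,d\mu_Y\bigg).\]
The result follows from the Cauchy--Schwarz inequality $(\widehat D\cdot\widehat V)^2\leq\widehat D^2\,\widehat V^2$.
\end{proof}

The radii will come from the following form of the implicit function theorem.

\begin{lemma}
\label{lem:radii}
Let $R\in\calO_L[c,y]$ vanish at $(c_0,y_0)\in\calO_L^2$, and suppose that $\eta:=\partial_yR(c_0,y_0)\neq 0$.
Let $B\geq 1$, and suppose that at each archimedean place we have $|R|_w\leq B$ on the bidisk of radius $1/B$ about $(c_0,y_0)$.
Then the branch $y(c)$ of $R=0$ through $(c_0,y_0)$ is analytic on open disks of radii $r_w\leq 1$, almost all equal to $1$,
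such that $r_w\leq 1/B$ for archimedean $w$, and
\[\sum_w\epsilon_w\log(1/r_w)=\log(16B^5).\]
\end{lemma}

\begin{proof}
The polynomial $\eta^{-2}R(c_0+\eta^2S,y_0+\eta X)$ has integral coefficients and no constant term, and its coefficient of $X$ is $1$.
Solving for $X$ gives a power series in $S$ with integral coefficients. So we may take $r_w=|\eta|_w^2$ at finite places.

At an archimedean place, $F(S,X):=B^{-1}R(c_0+S/B,y_0+X/B)$ is bounded by $1$ on the unit bidisk.
Its coefficient of $X$ is $b:=\eta/B^2$, so $|b|\leq 1$. For $|X|=|b|/4$ and $|S|<|b|^2/16$,
Cauchy's estimates and Schwarz's lemma give
\[|F(S,X)-bX|\leq 2|X|^2+2|S|<|bX|.\]
By Rouch\'e's theorem, we may take $r_w=|b|^2/(16B)=|\eta|_w^2/(16B^5)$.
The product formula for $\eta$ finishes the proof.
\end{proof}

\section{Covers that split at $p$}
\label{sec:split}
A \emph{cover} over a number field $K\supseteq K_0$ is a smooth, projective, geometrically irreducible curve $C$ over $K$,
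together with a nonconstant function $t\in K(C)$. We say that the type $(m,n)$ \emph{lifts} to $C$ if there are
$t_0\in Z_{m,n}$ and $x\in C(K(t_0))$ with $t(x)=t_0$.

\begin{thm}
\label{thm:split}
Let $K\supseteq K_0$ be a number field.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For all large admissible types, $\Gal(\Qbar/K)$ acts transitively on $Z_{m,n}$.
\item Let $C$ be a cover over $K$ such that $C^{\an}$ has more than one point above the Gauss point of the $t$-line.
Then no large admissible type lifts to $C$.
\end{enumerate}
\end{thm}

Both parts follow from one estimate, for which we need some notation.
Let $C$ be any cover over $K$, and let $\kappa:=\deg t$. Let $\eta_1,\dots,\eta_s\in C^{\an}$ be the points above
the Gauss point, with local degrees $\kappa_1,\dots,\kappa_s$ summing to $\kappa$.
Choose test functions $\psi_1,\dots,\psi_s$ on $C^{\an}$, compactly supported in $t^{-1}(\DD)$, with
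$\psi_i(\eta_i)=1$ and $\psi_i(\eta_j)=0$ for $j\neq i$. This is possible because $\DD$ is an open neighborhood of the Gauss point.
Enlarging $K$ only strengthens Theorem~\ref{thm:split}. We therefore assume that $K/K_0$ is Galois, and that
the $\psi_i$ are defined over the closure $k$ of $K$ in $\CC_p$.

The $\psi_i$ are locally constant off a finite graph, whose image meets only finitely many residue disks of the $t$-line.
For large $n$, none of these disks belongs to an element of $\Xi_n$.
Let $x\in C(\Qbar)$ be such that $t(x)$ reduces to some $\alpha\in\Xi_n$. The connected component of $x$ in the preimage of
this residue disk has some $\eta_i$ in its closure. Hence $\psi_i(x)=1$, and $\psi_j(x)=0$ for $j\neq i$.
We call $(\alpha,i)$ the \emph{label} of $x$. For $\sigma\in\Gal(\overline k/k)$, the label of $\sigma x$ is $(\sigma\alpha,i)$.

\begin{lemma}
\label{lem:balance}
Let $(m,n)$ be a large admissible type. Let $\Omega$ be an orbit of $\Gal(\Qbar/K)$ on $t^{-1}(Z_{m,n})\subseteq C(\Qbar)$,
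and let $S$ be the set of labels of its points. Then
\[\bigg(1-\frac{1}{\kappa\nu_n}\sum_{(\alpha,i)\in S}\kappa_i\bigg)^2=O\bigg(\frac{m+n}{nd^m}\bigg).\]
\end{lemma}

\begin{proof}
Let $Y$ be the smooth projective model of the curve of pairs $(x,z)$ with $x\in C$ and $\Phi_n(c(x),z)=0$, where $c=t-t^d$.
It is geometrically irreducible by Lemma~\ref{lem:connected}, and $c$ has degree $d\kappa\nu_n$ on it.
Let $p^h$ be the order of the residue field of $k$, and define
\[W:=\big\{\big(x,a_j(t(x))\big):x\in\Omega,\ j\geq m,\ h|j\big\}.\]
Step~2 below shows that these pairs are smooth points, so $W$ is a Galois-stable subset of $Y(\Qbar)$.

\smallskip
\textbf{Step 1}. We estimate the size of $W$. The points of $\Omega$ with a given label form a set stable under the inertia group of $k$.
By Lemma~\ref{lem:cluster}(c), this set maps onto a whole cluster. Thus $N\cdot\#S\leq\#\Omega\leq\kappa\nu_nN$.
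Since $\#W=\#\Omega\cdot n/\gcd(n,h)$, we obtain
\begin{equation}
\label{eq:Wsize}
\#W\geq\frac{nN}{h}\,\#S\qquad\text{and}\qquad\tau\leq nN.
\end{equation}

\textbf{Step 2}. We claim that there are radii as in Section~\ref{sec:hodge} with
\begin{equation}
\label{eq:Lambda}
\Lambda+2\tau\Theta=O(m+n).
\end{equation}
Fix a generator $y$ of $K(C)$ over $K(c)$ whose monic minimal polynomial $R$ lies in $\calO_K[c,y]$.
Let $(x,z_0)\in W$, and put $c_0:=c(x)$. For large types, $c_0$ is not a root of the discriminant of $R$.
Moreover, $\partial_z(f_c^n(z)-z)\equiv-1\pmod p$, so this derivative does not vanish at $(c_0,z_0)$.

At every archimedean place, the critical orbit of $f_{c_0}$ lies in the closed disk of radius $2$.
Let $A:=d\,3^{d-1}+1$. If we move $c_0$ and a point of this orbit by at most $A^{-(m+n)}$, then by induction the next $m+n$ iterates
move by at most $1$. Hence Lemma~\ref{lem:radii} applies both to $R$ at $(c_0,y(x))$ and to $f_c^n(z)-z$ at $(c_0,z_0)$,
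with $B=B_0A^{m+n}$ for a constant $B_0\geq 1$. The second branch lies on $\Phi_n=0$, because $z_0$ has exact period $n$.

Taking the smaller of the two radii at each place gives local inverses of $c:Y\to\PP^1$ with
$\Lambda\leq 2\log(16B^5)=O(m+n)$. On the archimedean disks we have $|c|\leq 3$ and $|a_{m+n}|\leq 3$, so we may take
$\Theta=O(d^{-m-n})$. Then $\tau\Theta=O(1)$ by~\eqref{eq:Wsize}, which proves the claim.

\smallskip
\textbf{Step 3}. By Lemma~\ref{lem:sheets}, the part of $Y^{\an}$ above $\DD$ is a disjoint union of copies of
$t^{-1}(\DD)\subseteq C^{\an}$, indexed by $\alpha\in\Xi_n$. Define
\[\varphi:=\sum_{i\,:\,(\alpha,i)\in S}\psi_i\quad\text{on the copy indexed by }\alpha,\]
and extend $\varphi$ by zero. This test function satisfies the hypothesis of Proposition~\ref{prop:hodge}, because the residue disks of the $t$-line above
that of $c_0$ all belong to elements of $\Xi_n$. In addition,
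\[\calE(\varphi)=O(\#S)\qquad\text{and}\qquad\int\varphi\,d\mu_Y=d\sum_{(\alpha,i)\in S}\kappa_i.\]

We claim that $\varphi=1$ on $W$. Let $x\in\Omega$ have label $(\alpha,i)$, and let $j\geq m$ be divisible by $h$.
By~\eqref{eq:whichsheet}, the corresponding point of $W$ lies on the copy indexed by $\alpha^{d^j}$.
Since $d^j$ is a power of $p^h$, some $\sigma\in\Gal(\overline k/k)$ induces the $d^j$-th power map on $\overline{\FF}_p$.
The point $\sigma x\in\Omega$ has label $(\alpha^{d^j},i)$. So this label lies in $S$, and the claim follows.

Recalling that $\tau=\#W/(d\kappa\nu_n)$, we deduce from Proposition~\ref{prop:hodge} and~\eqref{eq:Lambda} that
\[(\#W)^2\bigg(1-\frac{1}{\kappa\nu_n}\sum_{(\alpha,i)\in S}\kappa_i\bigg)^2=O\big(\#S\cdot\#W\cdot(m+n)\big).\]
Dividing by $(\#W)^2$ and applying~\eqref{eq:Wsize} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
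The bound in Lemma~\ref{lem:balance} tends to $0$ as $m\to\infty$, uniformly in $n$.

For part~(a), let $C$ be the $t$-line. For large admissible types, every orbit meets more than half of the clusters.
By Lemma~\ref{lem:cluster}(c), it contains each cluster that it meets. Hence there is only one orbit.

For part~(b), suppose $x\in C(K(t_0))$ lies above $t_0\in Z_{m,n}$, and let $\Omega$ be its orbit. Then $t$ is injective on $\Omega$.
By Lemma~\ref{lem:cluster}(c), the points of $\Omega$ above any one cluster form a single inertia orbit, so they share a label.
Each $\alpha$ therefore occurs in at most one element of $S$. Since $s\geq 2$, every $\kappa_i$ is at most $\kappa-1$, and the left side
of the estimate in Lemma~\ref{lem:balance} is at least $\kappa^{-2}$. This is impossible for large types.
\end{proof}

\section{Wildly ramified covers}
\label{sec:wild}
Extend the Gauss valuation $v$ of $\overline{k}_0(t)$ to an algebraic closure. Let $F^{\sh}$ be the strict henselization
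of $F:=k_0(t)$. It has uniformizer $\pi$, and its residue field is the separable closure of $\FF_p(t)$.
Its maximal tamely ramified extension is
\[F^{\tame}=\bigcup_{p\nmid e}F^{\sh}(\pi^{1/e}),\]
and the absolute Galois group of $F^{\tame}$ is a pro-$p$ group.

\begin{prop}
\label{prop:wild}
Let $Q\in k_0[t,y]$ be monic in $y$, with no root in $F^{\tame}$. Then for all large admissible types and all $t_0\in Z_{m,n}$,
the polynomial $Q(t_0,y)$ has no root in $k_0(t_0)$.
\end{prop}

\begin{proof}
Let $t_0\in Z_{m,n}$ reduce to $\alpha$, and put $\delta:=t_0-[\alpha]$. Let $L\subseteq\CC_p$ be the completion of the field
generated by $t_0$ over the maximal tamely ramified extension of $k_0$. By Lemma~\ref{lem:cluster}(a), the degree of $t_0$ over that extension is at most $N$, and
$v(\delta)=1/N$. Hence
\begin{equation}
\label{eq:valuegroup}
v(L^{\times})=\tfrac1N\ZZ_{(p)}.
\end{equation}

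\textbf{Step 1}. We first explain how to evaluate elements of $F^{\tame}$ at $t_0$. Let $\calO$ be the ring of integers of $k_0^{\ur}$.
Any finite subset of $F^{\tame}$ lies in a ring $A[\varpi,1/\pi]$. Here $\varpi^e=\pi$ with $p\nmid e$, and $A$ is a subring of the
valuation ring of $F^{\sh}$ that is \'etale over $\calO[t]$. After localizing $A$, we may assume that
$X:=\operatorname{Spec}(A/\pi A)$ is an irreducible curve.

The image of $X$ in the $t$-line omits only finitely many points. So for large $n$ there is a point $x\in X(\overline{\FF}_p)$ above $\alpha$.
Completing at $x$ gives a homomorphism $A\to\widehat{\calO}[[t-[\alpha]]]$. Substituting $t=t_0$ then gives a homomorphism
$A[\varpi,1/\pi]\to L$, which we write as $g\mapsto g(t_0)$. We will apply it to finitely many elements, all chosen independently of the type.

\smallskip
\textbf{Step 2}. Let $Q_1$ be any monic irreducible factor of $Q$ over $F^{\tame}$. It has degree greater than $1$, so the field
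$F^{\tame}[y]/(Q_1)$ contains a cyclic extension of $F^{\tame}$ of degree $p$. Since $k_0$ contains the $p$-th roots of unity,
there are $g\in F^{\tame}$, not a $p$-th power, and $B\in F^{\tame}[y]$ such that $Q_1$ divides $B^p-g$.
Now evaluate these identities at $t_0$. A root of $Q(t_0,y)$ in $L$ is a root of one of the factors, and it makes the corresponding $g(t_0)$ a $p$-th power in $L$.
We must show that this cannot happen for large types.

We are free to multiply $g$ by a $p$-th power. We claim that we may therefore assume that
\[g=\theta,\qquad\text{or else}\qquad g=1+\theta\ \text{ with }\ 0<v(\theta)<\frac{p\,v(p)}{p-1},\]
where $\theta=\varpi^jb$ for a unit $b$ of $F^{\sh}(\varpi)$, and
\begin{equation}
\label{eq:normal}
p\nmid j\qquad\text{or}\qquad\text{the reduction $\overline b$ is not a $p$-th power}.
\end{equation}
Indeed, if~\eqref{eq:normal} fails for $\theta=g$, we can divide by a $p$-th power to reach $g=1+\theta$ with $v(\theta)>0$.
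If $v(\theta)\geq p\,v(p)/(p-1)$, then $g$ is a $p$-th power by Hensel's lemma, because the residue field is separably closed; so this does not occur.
If~\eqref{eq:normal} still fails, say $\overline b=\overline s^{\,p}$, then dividing $g$ by $(1+\varpi^{j/p}s)^p$ increases $j$.
The process must stop, and the claim follows. We take $A$ large enough that $b$ is a unit of $A[\varpi]$.

\smallskip
\textbf{Step 3}. Suppose that $g(t_0)$ is a $p$-th power in $L$. Fix $\rho>0$ with $\rho\leq\min\{1/d,1/e\}$; in the case
$g=1+\theta$, require also that $\rho\leq v(p)-(1-1/p)v(\theta)$. Let $\Pi\subseteq L^{\times}$ be the group of elements of the form
$s^p(1+\epsilon)$ with $s\in L^{\times}$ and $v(\epsilon)\geq\rho$.

We have $\theta(t_0)\in\Pi$. This is clear if $g=\theta$. If instead $1+\theta(t_0)=(1+s)^p$, then $v(s)=v(\theta)/p$ by the Newton polygon,
and $v(\theta(t_0)-s^p)\geq v(p)+v(s)\geq v(\theta)+\rho$. By Lemma~\ref{lem:cluster}(b), we also have $\pi a_{m-1}(t_0)\in\Pi$.
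Hence $\Pi$ contains the unit
\[u:=\frac{\theta(t_0)^e}{(\pi a_{m-1}(t_0))^j}=b(t_0)^e\,a_{m-1}(t_0)^{-j}.\]

\textbf{Step 4}. Let $\beta:=\alpha^N$, an element of $\Xi_n$ different from $\alpha$. By~\eqref{eq:aimodp} and the equality $v(\delta^N)=1$, we have
$a_{m-1}(t_0)\equiv t_0-[\beta]\pmod\pi$. Therefore
\[u\equiv\sum_{l\geq 0}[\gamma_l]\,\delta^l\pmod\varpi,\]
where $\sum\gamma_l(t-\alpha)^l$ is the expansion at $x$ of the function $\overline b^{\,e}(t-\beta)^{-j}$ on $X$.
The logarithmic derivative of this function is
\[\frac{e}{\overline b}\,\frac{d\overline b}{dt}-\frac{j}{t-\beta}.\]
If $p|j$, it is nonzero by~\eqref{eq:normal}. If $p\nmid j$, it vanishes identically for at most one value of $\beta$,
which is not in $\Xi_n$ for large $n$. Its degree as a function on $X$ is bounded independently of $\beta$, and so is its order of vanishing at $x$.
Thus there is an index $i$ with $p\nmid i$ and $\gamma_i\neq 0$, and the least such $i$ is bounded independently of the type.

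Take $m$ so large that $i/N<\rho$, and set
\[s_0:=\sum_{l<i,\ p|l}[\gamma_l^{1/p}]\,\delta^{l/p}\in L.\]
Then $v(u-s_0^p)=i/N$. By Step~3, there is a unit $s\in L$ with $v(u-s^p)\geq\rho$, and hence $v(s^p-s_0^p)=i/N<v(p)$.
Since $s^p-s_0^p\equiv(s-s_0)^p\pmod p$, we conclude that $v(s-s_0)=i/(pN)$. This contradicts~\eqref{eq:valuegroup}.
\end{proof}

\section{Proving Theorems~\ref{thm:main} and~\ref{thm:nodiv}}
\label{sec:finish}
We can now handle an arbitrary cover.

\begin{prop}
\label{prop:nolift}
Let $C$ be a cover over $K_0$ with $\kappa:=\deg t\geq 2$. There is an integer $T_C\geq 1$ such that no large admissible type
with $T_C|n$ lifts to $C$. One may take $T_C=1$ if $C^{\an}$ has more than one point above the Gauss point, or if
$K_0(C)/K_0(t)$ is Galois.
\end{prop}

\begin{proof}
Let $Q\in K_0[t,y]$ be the minimal polynomial of a generator of $K_0(C)$ over $K_0(t)$ that is integral over $K_0[t]$.
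If $C^{\an}$ has more than one point above the Gauss point, or if $Q$ has no root in $F^{\tame}$, then we may take $T_C=1$ by
Theorem~\ref{thm:split}(b) or Proposition~\ref{prop:wild}, respectively. So assume that there is only one such point, and that
$Q$ has a root in $F^{\sh}(\varpi)$, where $\varpi^e=\pi$ and $p\nmid e$.

Let $k:=k_0(\varpi)$, which has residue field $\FF_p$. The Gauss valuation of $k(t)$ has a unique extension to $k(C)$,
and this extension is unramified. Its residue field $E$ is therefore separable of degree $\kappa$ over $\FF_p(t)$.
Moreover, $\FF_p$ is algebraically closed in $E$, since otherwise the valuation would split after an unramified extension of $k$.

Lift a generator of $E$ to an element of $k(C)$. By the uniqueness of the extension, the lift is integral over the Gauss valuation ring.
After multiplying it by a suitable element of $\calO_k[t]$ with nonzero reduction, its monic minimal polynomial $R$ lies in $\calO_k[t,y]$.
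The reduction $\overline R\in\FF_p[t,y]$ is separable of degree $\kappa$ in $y$, and it is absolutely irreducible.
Let $\FF_{p^{T_C}}$ be the field of constants of its splitting field. If $K_0(C)/K_0(t)$ is Galois, then so is $E/\FF_p(t)$, and $T_C=1$.

Suppose that a large admissible type with $T_C|n$ lifts to $C$. By Theorem~\ref{thm:split}(a), \emph{every} $t_0\in Z_{m,n}$ is then the image
of a point of $C(K_0(t_0))$. Thus $R(t_0,y)$ has a root in $k(t_0)$.
Let $\alpha$ be the reduction of $t_0$. The extension $k(t_0)/k_0([\alpha])$ has degree at most $eN$, and its ramification index
is divisible by both $e$ and $N$. So it is totally ramified, and the residue field of $k(t_0)$ is $\FF_p(\alpha)\subseteq\FF_{d^n}$.
Consequently, $\overline R(\alpha,y)$ has a root in $\FF_{d^n}$ for all $\alpha\in\Xi_n$, and hence for all but $O(d^{n/2})$ elements $\alpha\in\FF_{d^n}$.

On the other hand, because $T_C|n$, the splitting field of $\overline R$ over $\FF_{d^n}(t)$ involves no extension of constants.
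Its Galois group is transitive of degree $\kappa\geq 2$, so by Jordan's lemma it contains an element with no fixed point.
By the Chebotarev density theorem for function fields \cite[Proposition~6.4.8]{FJ}, there are at least
$d^n/\kappa!-O(d^{n/2})$ elements $\alpha\in\FF_{d^n}$ for which $\overline R(\alpha,y)$ has no root in $\FF_{d^n}$.
For large $n$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be a finite Galois extension of $K_0(t)$ that contains $K$ and a root $y$ of $P$, and let $\Gamma:=\Gal(M/K_0(t))$.
Let $K_1$ be the field of constants of $M$. Consider a large admissible type.
By Theorem~\ref{thm:split}(a) and Lemma~\ref{lem:cluster}(a), the polynomial $G_{d,m,n}^{\zeta}(t-t^d)$ is irreducible over $K_1$.
In particular, $G_{d,m,n}^{\zeta}$ is irreducible over $K$. It defines a place $\mathfrak{p}$ of $K_0(c)$ that is inert in $K_0(t)$, meaning that
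its residue degree equals the degree of the extension. Let $\mathfrak{q}$ be the place of $K_0(t)$ above $\mathfrak{p}$, with residue field $K_0(t_0)$.
For large types, $\mathfrak{q}$ is unramified in $M$.

Suppose $\mathfrak{q}$ is not inert in $M$. Then a decomposition group above $\mathfrak{q}$ lies in a maximal subgroup $H$ of $\Gamma$.
The fixed field $M^H$ has a place above $\mathfrak{q}$ with residue field $K_0(t_0)$. The constants of $M^H$ thus embed in
both $K_0(t_0)$ and $K_1$. These two fields are linearly disjoint over $K_0$, and $K_1/K_0$ is Galois, so $M^H$ has field of constants $K_0$.
Hence $M^H=K_0(C)$ for a cover $C$ over $K_0$ of degree at least $2$, and $(m,n)$ lifts to $C$.

Only finitely many covers $C$ arise from maximal subgroups of $\Gamma$. Let $T$ be a sufficiently large common multiple of their integers $T_C$.
For $(m,n)$ as in the theorem, Proposition~\ref{prop:nolift} shows that $\mathfrak{q}$ is inert in $M$.
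Then $\mathfrak{p}$ is inert in $M$, and hence in every intermediate field. In particular, the place of $K(c)$ defined by $G_{d,m,n}^{\zeta}$
is inert in $K(c,y)$. For large types, $c_0$ is not a root of the leading coefficient or the discriminant of $P$,
so $P(c_0,y)$ is irreducible over $K(c_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nodiv}]
The irreducibility of $G_{d,m,n}^{\zeta}$ follows from Theorem~\ref{thm:split}(a).
The preceding proof shows that $\mathfrak{p}$ is inert in $M$ for all large admissible types, provided $T_C=1$ for every cover $C$ arising from a maximal subgroup of $\Gamma$.
Galois groups of subextensions of $M$ are then unchanged by specializing at $c_0$.

For part~(1), let $M$ be generated over $K_0(t)$ by the conjugates of $K$ and the roots of $\Phi_\ell$.
By Lemma~\ref{lem:sheets}, these roots are analytic functions on $\DD$. So every cover $C$ with $K_0(C)\subseteq M$ has exactly
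$\deg t$ points above the Gauss point, and we may take $T_C=1$. Thus the Galois group of $\Phi_\ell(c_0,z)$ over $K(c_0)$ equals that of
$\Phi_\ell$ over $K(c)$. The latter commutes with $f_c$, so by~\eqref{eq:wreath} it is the full wreath product.

For part~(2), the elements $\zeta,g_1,\dots,g_r$ are independent modulo $p$-th powers in $K_0(c)^{\times}$. Their $p$-th roots
therefore generate an abelian extension $E$ of $K_0(c)$ of degree $p^{r+1}$. Take $M:=E(t)$. Then $\Gamma$ is abelian, so every cover that arises is Galois, and again $T_C=1$.
Hence the $p$-th roots of $\zeta,g_1(c_0),\dots,g_r(c_0)$ generate an extension of $K_0(c_0)=\QQ(c_0)$ of degree $p^{r+1}$.
Kummer theory gives the desired independence.
\end{proof}

\end{document}
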